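\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dep}{dep}

\begin{document}
\title{On the graph of $p$-groups of fixed coclass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A group of order $p^n$ and nilpotency class $c$ is said to have {\bf coclass} $n-c$. The {\bf coclass graph} $\cG(p,r)$ has a vertex for each isomorphism type of finite $p$-groups of coclass $r$. A group $G$ of class $c$ is joined to its {\bf parent} $G/\gamma_c(G)$ whenever the latter also has coclass $r$. We write $\cD(G)$ for the rooted tree formed by $G$ and its descendants.

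Let $S$ be an infinite pro-$p$ group of coclass $r$. For large $l$ we have $\gamma_l(S)\cong\Z_p^d$, where $d$ is the {\bf dimension} of $S$, and the groups $S_j=S/\gamma_{l+j}(S)$ form an infinite path in $\cG(p,r)$. The {\bf branch} $\cB_j$ is the tree $\cD(S_j)$ with $\cD(S_{j+1})$ removed. By the coclass theorems (see \cite{LM}) there are only finitely many groups $S$, and their branches with large $j$ contain all but finitely many vertices of $\cG(p,r)$.

In this note we describe these branches. When their depth is bounded, as it always is for $p=2$, they eventually repeat. This was conjectured by Newman and O'Brien \cite{NO} and proved by du Sautoy \cite{duS} and by Eick and Leedham-Green \cite{EL}. For odd $p$ both the depth and the width of the branches can be unbounded. Conjecture W of Eick, Leedham-Green, Newman and O'Brien \cite{ELNO} predicts that $\cG(p,r)$ can nevertheless be built from a finite subgraph by periodic patterns.

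Our main result is that each branch is obtained from an earlier one by a fixed substitution. For a rooted tree $\cX$, let $\cX(e)$ be the set of vertices of depth $e$, and $\cX[e]$ the subtree on the vertices of depth at most $e$.

\begin{theorem}\label{main}
Let $p$ be any prime, let $S$ be an infinite pro-$p$ group of finite coclass and dimension $d$, and fix a residue class modulo $d$. There are an integer $e$, a finite rooted tree $\cA$, a map $\nu\colon\cA(e+d)\to\cA(e)$ and, for all large $j$ in this class, isomorphisms $\iota_j\colon\cA\to\cB_j[e+d]$ such that
$$\cD\bigl(\iota_{j+d}(v)\bigr)\cong\cD\bigl(\iota_j(\nu(v))\bigr)\quad\text{for all }v\in\cA(e+d).$$
\end{theorem}

Thus $\cB_{j+d}$ is obtained by attaching to $\cA$ certain subtrees of $\cB_j$, by a rule which does not depend on $j$. In particular, the whole graph $\cG(p,r)$ is determined by a finite subgraph and finitely many maps between finite sets.

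Conjecture W concerns the branches of unbounded depth and involves two periodicities. For a suitable constant $k$ and large $j$, the branches $\cB_j$ and $\cB_{j+d}$ should agree down to depth $\dep\cB_j-k$. Moreover, each group $k$ levels above the bottom of $\cB_{j+d}$ should have the same descendant tree as some group $k$ levels above the bottom of $\cB_j$. The next theorem gives both statements for every $k\ge 2k_0$, and so it proves the conjecture.

\begin{theorem}\label{main2}
Let $S$ be as above. There are constants $k_0$ and $e_0$ such that for all large $j$ the following hold.

1. $\cB_j[j-k_0]\cong\cB_{j+d}[j-k_0]$.

2. For every $e\ge e_0$, the trees $\cD(G)$ with $G\in\cB_j(e)$ and the trees $\cD(G)$ with $G\in\cB_{j+d}(e+d)$ have the same set of isomorphism types.

3. Either $\dep\cB_j<e_0$ and $\cB_{j+d}\cong\cB_j$, or $|\dep\cB_j-j|\le k_0$ and $\dep\cB_{j+d}=\dep\cB_j+d$.
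\end{theorem}

As far as we know, only special cases were available. The papers \cite{duS,EL} show that $\cB_j[e]$ is eventually periodic in $j$ for each fixed $e$, and Dietrich \cite{D1} proved part 1 for coclass $1$. Statements like part 2 were known for portions of the graph: in coclass $1$ under restrictions on $p$ or on the automorphism groups \cite{D2,DE,CDEM}, and for the so-called skeleton groups in some further cases \cite{ELNO,DS}. We do not use these results. Our proof involves compactness, and it gives no explicit values for the constants.

Theorem \ref{main} also yields a refinement of du Sautoy's theorem \cite{duS} that the generating function counting the $p$-groups of coclass $r$ by order is rational.

\begin{corollary}\label{rat}
For large $j_0$, the series $\sum_{j\ge j_0}\sum_{e\ge0}|\cB_j(e)|\,t_1^jt_2^e$ is a rational function of $t_1$ and $t_2$.
\end{corollary}

The method resembles the linearization used by Jaikin-Zapirain \cite{J} to count the characters of a $p$-adic analytic group. There the characters are replaced by orbits on finite quotients of the dual of the Lie algebra of an open normal subgroup. The finite quotient group is handled by a free presentation, and all the finite levels are studied at once on a single compact $p$-adic set. We use a free presentation as in \cite{J}, and describe the groups in a branch by orbits of linear forms with values in $\gamma_l(S)$. The last step in \cite{J} is $p$-adic integration, which would not control the period. Our last step is a rescaling along slices to the orbits, in the spirit of Luna \cite{Lu}. The description of the groups of fixed coclass as quotients of one analytic group, up to its automorphisms, is due to du Sautoy \cite{duS}. The space $W$ of Section \ref{linear} is the space of homomorphisms from which Leedham-Green and McKay build the skeleton groups \cite{LM}.

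Section \ref{corr} contains the correspondence between groups and orbits, and Section \ref{linear} studies its linear part. In Section \ref{upper} we prove Theorem \ref{main2}(1) and bound the depth of a branch. The slices are constructed in Section \ref{slices}. They are applied in Section \ref{final}, where the remaining statements are proved.

Subgroups and submodules are closed, and homomorphisms are continuous. We write $\gamma_i(G)$ for the lower central series, with $\gamma_1(G)=G$, and $\dep\cX$ for the maximal depth of a vertex of $\cX$. A module $N$ over a pro-$p$ group $U$ is {\bf uniserial} if the submodules $N_0=N$, $N_{i+1}=[N_i,U]$ satisfy $|N_i:N_{i+1}|=p$ whenever $N_i\ne0$. By Nakayama's lemma, every non-zero submodule of such a module is one of the $N_i$. The basic facts on $p$-adic Lie groups that we use can be found in \cite{Se}.

\section{Correspondence between groups and orbits}\label{corr}
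In this section we identify the descendants of $S_j$ with the orbits of a compact group. We need two results of coclass theory, due to Leedham-Green \cite{LG} and Shalev \cite{Sh} (see also \cite{LM}).

\begin{itemize}
\item[(A)] Every finite $p$-group of coclass $r$ has a normal subgroup of class at most $2$, abelian if $p=2$, whose index is bounded in terms of $p$ and $r$.
\item[(B)] For all large $i$, the group $S/\gamma_i(S)$ has coclass $r$, $\gamma_i(S)\cong\Z_p^d$ and $|\gamma_i(S):\gamma_{i+1}(S)|=p$.
\end{itemize}

Fix $l\ge2$ such that (B) holds for all $i\ge l$. By (A) we may also assume that $\gamma_l(G)$ has class at most $2$, and is abelian if $p=2$, for every finite $p$-group $G$ of coclass $r$. Increasing $l$ only shifts the numbering of the branches.

Put $T=\gamma_l(S)$ and $T_i=\gamma_{l+i}(S)$, written additively, and let $R=S/T$. The module $T$ is uniserial. Hence $pT_i=T_{i+d}$, and $T\otimes\Q_p$ is an irreducible $R$-module.

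Let $\Phi\to S$ be a free pro-$p$ presentation with the minimal number of generators, and let $\Phi_0$ be the preimage of $T$. Since $l\ge2$, it lies in the Frattini subgroup of $\Phi$. Put $\Phi_1=\gamma_3(\Phi_0)$ if $p$ is odd and $\Phi_1=\gamma_2(\Phi_0)$ if $p=2$, and define
$$U=\Phi/\Phi_1,\qquad \Lambda=\Phi_0/\Phi_1 .$$
We have an epimorphism $\pi\colon U\to S$ with $\pi^{-1}(T)=\Lambda$.

\begin{lemma}\label{lift}
Let $\theta_1,\theta_2\colon U\to G$ be epimorphisms onto a pro-$p$ group such that $\theta_i^{-1}(\gamma_l(G))=\Lambda$ for $i=1,2$. Then $\theta_2=\theta_1g$ for an automorphism $g$ of $U$ which preserves $\Lambda$.
\end{lemma}
\begin{proof}
Regard the $\theta_i$ as defined on $\Phi$. Since $\Phi$ is free, it has an endomorphism $g$ with $\theta_1g=\theta_2$. The kernel of $\theta_1$ lies in the Frattini subgroup, so $g$ is surjective, and hence an automorphism. By hypothesis $g^{-1}(\Phi_0)=\Phi_0$, and so $g$ induces an automorphism of $U$.
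\end{proof}

The group $\Lambda$ is torsion-free of class at most $2$, because $\Phi_0$ is free. For odd $p$, Baer's correspondence \cite{Ba} makes it a Lie algebra over $\Z_p$, whose bracket is the group commutator and in which $xy=x+y+\frac12[x,y]$. For $p=2$ we regard $\Lambda$ as an abelian Lie algebra. In both cases $\Lambda$ is a free $\Z_p$-module of finite rank, and group automorphisms act linearly on it. Its normal subgroups are its ideals, and their multiplicative and additive cosets coincide. Conjugation by $x\in\Lambda$ is the map $y\mapsto y+[x,y]$. Thus the normal subgroups of $U$ contained in $\Lambda$ are exactly the $U$-submodules of $\Lambda$. For such a submodule $X$, the commutator $[X,U]$ is the same in the group and in the module.

Let $\Gamma\le\GL(\Lambda)$ be the group induced by the automorphisms of $U$ that preserve $\Lambda$. It is compact, and it contains the image of $U$ as a normal subgroup.

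Let $K$ be the kernel of $\pi$, so that $[\Lambda,\Lambda]\subseteq K$. Choose a splitting $\Lambda=K\oplus T$ of $\Z_p$-modules and put
$$M=\Hom_{\Z_p}(K,T),\qquad M_i=\Hom_{\Z_p}(K,T_i),\qquad I_j=K\oplus T_j.$$
Then $M_{i+d}=pM_i$, $U/I_j=S_j$ and $I_j=K\gamma_{l+j}(U)$. An endomorphism $g$ of $\Lambda$ has four blocks
$$g_{11}\colon K\to K,\quad g_{12}\colon T\to K,\quad g_{21}\colon K\to T,\quad g_{22}\colon T\to T.$$
For $\phi\in M$ and $m\ge0$ define
$$I(\phi,m)=\{y+\phi(y)+t\mid y\in K,\ t\in T_m\}.$$
For fixed $m$, this lattice and the class of $\phi$ modulo $M_m$ determine each other. It is the kernel of the surjection
\begin{equation}\label{rho}
\rho\colon\Lambda\to T/T_m,\qquad \rho(y+t)=t-\phi(y)\quad(y\in K,\ t\in T).
\end{equation}

We call an open $U$-submodule $I$ of $\Lambda$ {\bf admissible} if $U/I$ has coclass $r$. The group $U/\Lambda=R$ has coclass $r$ and class $l-1$. So $I$ is admissible if and only if $\gamma_l(U/I)=\Lambda/I$ and $\Lambda/I$ is uniserial.

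\begin{lemma}\label{adm}
Let $m\ge j\ge 2d$. The admissible submodules of index $p^m$ in $\Lambda$ which lie in $I_j$ are exactly the $U$-invariant lattices $I(\phi,m)$ with $\phi\in M_j$. If $m>j$, the parent of $U/I(\phi,m)$ is $U/I(\phi,m-1)$.
\end{lemma}
\begin{proof}
Let $I\subseteq I_j$ be admissible of index $p^m$, and put $N=\Lambda/I$. Then $N/N_j=T/T_j$. The submodule $pN$ has image $T_d/T_j\neq0$ there, so $pN=N_d$. Consequently $pN_i=N_{i+d}$ for all $i$. The summand $T$ of $\Lambda$ covers $N/pN$, and so it maps onto $N$. It follows that $T_i$ maps onto $N_i$, first for $0\le i\le d$ and then, multiplying by powers of $p$, for all $i$. Therefore $I+T=\Lambda$ and $I\cap T=T_m$. This means that $I=I(\phi,m)$ for some $\phi\in M$, and $\phi\in M_j$ because $I\subseteq I_j$.

Conversely, let $\phi\in M_j$ and suppose that $I=I(\phi,m)$ is $U$-invariant. Identify $N=\Lambda/I$ with $T/T_m$ by (\ref{rho}). Then $u\in U$ acts on $N$ as $u_{22}-\phi u_{12}$, and $u_{22}$ is its usual action on $T$. We have $\phi u_{12}\in p^2\End(T)$, and every element of $p^2\End(T)$ maps $T_i$ into $T_{i+2}$. So the two actions agree on each $T_i/T_{i+2}$. Downward induction on $i$ now gives $[T_i/T_m,U]=T_{i+1}/T_m$ for $i<m$, and $N$ is uniserial. Its submodule $\gamma_l(U/I)$ maps onto $\gamma_l(S_j)=T/T_j$, so it equals $N$. Hence $I$ is admissible. The last non-trivial term of the lower central series of $U/I$ is $T_{m-1}/T_m=I(\phi,m-1)/I$, which gives the statement about parents.
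\end{proof}

For $j\ge2d$ let $\Gamma_j$ be the stabilizer of $I_j$ in $\Gamma$. Since $I_j=K\gamma_{l+j}(U)$, we have
$$\Gamma_j=\{g\in\Gamma\mid g_{21}\in M_j\}.$$
An element $g\in\Gamma_j$ is block triangular modulo $p$, so $g_{11}$ is invertible. It induces an automorphism of $S_j$, so $g_{22}$ preserves $T_0,\dots,T_d$, and hence all the $T_i$. For $\phi\in M_j$, it maps the graph of $\phi$ onto the graph of
\begin{equation}\label{frac}
g[\phi]=(g_{21}+g_{22}\phi)(g_{11}+g_{12}\phi)^{-1}\in M_j.
\end{equation}
This defines an action of $\Gamma_j$ on $M_j$. For $m\ge j$ we have
\begin{equation}\label{equiv}
gI(\phi,m)=I(g[\phi],m).
\end{equation}
Indeed, if $t\in T_m$, then $g_{22}t\in T_m$ and $g[\phi](g_{12}t)\in p^{\lfloor m/d\rfloor+2}T\subseteq T_m$. So the left side is contained in the right side, and both have index $p^m$. In particular $\Gamma_j$ acts on the finite set $M_j/M_m$.

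\begin{theorem}\label{corresp}
Let $m\ge j\ge2d$. The map $\phi\mapsto U/I(\phi,m)$ induces a bijection from the set of $\Gamma_j$-orbits on the $U$-fixed points of $M_j/M_m$ to the set of vertices of depth $m-j$ in $\cD(S_j)$. Passing to the parent corresponds to reduction modulo $M_{m-1}$.
\end{theorem}
\begin{proof}
By (\ref{equiv}) and Lemma \ref{adm}, the fixed points correspond to the admissible $I\subseteq I_j$ of index $p^m$. Each $U/I$ is a descendant of $S_j$.

Let $G$ be any descendant of $S_j$. The map $\Phi\to S_j\cong G/\gamma_{l+j}(G)$ lifts to a homomorphism $\Phi\to G$, which is surjective by the Frattini argument. It maps $\Phi_0$ onto $\gamma_l(G)$. By the choice of $l$ it factors through $U$, and its kernel in $U$ is admissible and lies in $I_j$.

Submodules in the same $\Gamma_j$-orbit give isomorphic groups. Conversely, let $I,I'\subseteq I_j$ be admissible with $U/I\cong U/I'$. Lemma \ref{lift} gives $g\in\Gamma$ with $gI=I'$. Since $I\gamma_{l+j}(U)=I_j=I'\gamma_{l+j}(U)$, we have $g\in\Gamma_j$.
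\end{proof}

\section{Linearization}\label{linear}
We now study the action (\ref{frac}) near $\phi=0$. Put $V=M\otimes\Q_p$, and define $M_i$ for negative $i$ by $M_{i-d}=p^{-1}M_i$. We use the ultrametric norm on $V$ given by $\|x\|=p^{-i/d}$ for $x\in M_i\setminus M_{i+1}$.

Let $H=\bigcap_j\Gamma_j$ be the stabilizer of $K$ in $\Gamma$. It contains the image of $U$. Besides the action (\ref{frac}), it has the linear isometric action
$$hx=h_{22}\,x\,h_{11}^{-1}\qquad(h\in H,\ x\in V).$$
Let $\mathfrak g\subseteq\End(\Lambda)\otimes\Q_p$ be the Lie algebra of $\Gamma$. The Lie algebra of $H$ is $\mathfrak h=\{Y\in\mathfrak g\mid Y_{21}=0\}$. Define
$$Z=\{x\in V\mid ux=x\text{ for all }u\in U\},\qquad B=\{Y_{21}\mid Y\in\mathfrak g\}.$$
Both subspaces are $H$-invariant, since $H$ normalizes the image of $U$ and $(hYh^{-1})_{21}=h_{22}Y_{21}h_{11}^{-1}$. Choose a linear map $v\mapsto Y_v$ from $B$ to $\mathfrak g$ with $(Y_v)_{21}=v$. Its image is a complement to $\mathfrak h$.

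For small $v\in B$ and $\phi\in V$, the expansion of (\ref{frac}) gives
\begin{equation}\label{taylor}
(\exp(Y_v)h)[\phi]=v+h\phi+q(v,h,\phi)+O\bigl(\max(\|v\|,\|\phi\|)^3\bigr),
\end{equation}
uniformly in $h\in H$. Here $q$ is continuous, and it is homogeneous of degree $2$ in $(v,\phi)$.

\begin{lemma}\label{gammaj}
For large $j$ we have $\Gamma_j=\{\exp(Y_v)h\mid v\in B\cap M_j,\ h\in H\}$. Moreover, $B\subseteq Z$.
\end{lemma}
\begin{proof}
The elements $g=\exp(Y_v)h$ with $v$ small and $h\in H$ form a neighbourhood of $H$ in $\Gamma$. By compactness it contains $\Gamma_j$ for large $j$. Such an element $g$ lies in $\Gamma_j$ if and only if $g[0]=g_{21}g_{11}^{-1}\in M_j$, and $\|g[0]\|=\|v\|$ by (\ref{taylor}). This proves the first statement.

The lattice $\exp(Y_v)K$ is $U$-invariant. So $\phi=\exp(Y_v)[0]$ satisfies $u[\phi]=\phi$ for all $u\in U$. Comparing the linear terms in $v$, we obtain $uv=v$.
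\end{proof}

Put $W=Z/B$. For $z\in Z$ define an alternating bilinear map on $T$, with values in $T\otimes\Q_p$, by
$$\beta_z(t,t')=z([t,t']),$$
where the bracket is taken in $\Lambda$.

\begin{lemma}\label{bracket}
The map $z\mapsto\beta_z$ induces an $H$-equivariant embedding of $W$ in $\Hom(\wedge^2T,T)\otimes\Q_p$, where $h\in H$ acts on $T$ by $h_{22}$.
\end{lemma}
\begin{proof}
The elements of $Z$ are the $U$-homomorphisms $K\to T\otimes\Q_p$. As $\Lambda$ acts trivially on $T$, each $z\in Z$ vanishes on $[\Lambda,K]$. So $z([x,x'])$ depends only on the images of $x,x'\in\Lambda$ in $T$. This gives the equivariance. It also shows that $\beta_z=0$ if and only if $z$ vanishes on $[\Lambda,\Lambda]$. Since $\Gamma$ preserves $[\Lambda,\Lambda]\subseteq K$, every element of $B$ has this property.

Conversely, suppose that $z\in Z$ vanishes on $[\Lambda,\Lambda]$. By Maschke's theorem, a non-zero multiple of $z$ extends to an $R$-homomorphism $\zeta\colon\Lambda/[\Lambda,\Lambda]\to T$. In the exact sequence
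$$H^1(U,T)\to\Hom_R(\Lambda/[\Lambda,\Lambda],T)\to H^2(R,T)$$
the last group is killed by $|R|$. After multiplying by $|R|$, we may therefore assume that $\zeta$ is the restriction of a $1$-cocycle $\delta\colon U\to T$.

For $s\in\Z_p$, the map $\pi_s(x)=(s\delta(x))\cdot\pi(x)$ is a homomorphism $U\to S$ which agrees with $\pi$ modulo $T$. So it is surjective, and by Lemma \ref{lift} its kernel is $g_sK$ for some $g_s\in\Gamma$. On $\Lambda$ we have $\pi_s=\pi+s\zeta$. Hence, for small $s$, the lattice $g_sK$ is the graph of
$$\phi_s=-s\,\zeta|_K+O(|s|^2).$$
In particular, for any given $j$ we have $g_s\in\Gamma_j$ when $s$ is small enough. By Lemma \ref{gammaj} and (\ref{taylor}), $\phi_s=g_s[0]=v_s+O(|s|^2)$ with $v_s\in B$. Dividing by $s$ and letting $s\to0$, we get $\zeta|_K\in B$. Thus $z\in B$.
\end{proof}

\begin{corollary}\label{semisimple}
Every subgroup of $H$ acts semisimply on $W$.
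\end{corollary}
\begin{proof}
Let $H_0\le H$. Its image in $\GL(T)$ normalizes the finite image of $R$. So a subgroup of finite index in $H_0$ acts on $T\otimes\Q_p$ through the division algebra $\End_R(T\otimes\Q_p)$. The $\Q_p$-span of its image is again a division algebra. Hence this subgroup, and with it $H_0$, acts semisimply on $T\otimes\Q_p$. In characteristic zero, duals and tensor products of finite-dimensional semisimple representations of any group are semisimple (Chevalley \cite{Ch}). Now apply Lemma \ref{bracket}.
\end{proof}

\section{The upper part of a branch}\label{upper}
After increasing $l$ by less than $d$, we can move any given residue class of branches to the class of $0$. So from now on $j=nd$, with $n$ large. Then $M_j=p^nM$, and we write $\phi=p^nx$ with $x\in M$. In this way all the branches are described on the same compact set $M$.

Let $A=(B\cap M)\rtimes H$. This compact group acts on $V$ by affine isometries: if $\alpha=(w,h)$, then $\alpha x=w+hx$. It preserves $M$ and $Z$. We call $h$ the {\bf linear part} of $\alpha$, and we regard $H$ as a subgroup of $A$. For $x\in M$ put
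$$\alpha*_nx=p^{-n}\,(\exp(Y_{p^nw})h)[p^nx].$$
By Lemma \ref{gammaj}, the maps $x\mapsto\alpha*_nx$ are exactly the transformations of $M$ induced by $\Gamma_{nd}$. By (\ref{taylor}),
\begin{equation}\label{kappa}
\alpha*_nx=\alpha x+p^n\kappa_n(\alpha,x),
\end{equation}
where $\kappa_n$ converges uniformly on $A\times M$ to the continuous function $(\alpha,x)\mapsto q(w,h,x)$. Fix an integer $c_0\ge0$ such that $\|\kappa_n\|\le p^{c_0}$ for all large $n$.

\begin{defn}
A point $x\in M$ is {\bf $(n,e)$-stable} if $u*_nx\equiv x\pmod{M_e}$ for all $u\in U$. Two such points $x$ and $\tilde x$ are {\bf $(n,e)$-equivalent} if $\alpha*_nx\equiv\tilde x\pmod{M_e}$ for some $\alpha\in A$.
\end{defn}

By Theorem \ref{corresp}, the vertices of depth $e$ in $\cD(S_{nd})$ are the $(n,e)$-equivalence classes of $(n,e)$-stable points. A point which represents a vertex also represents its parent. The point $0$ represents $S_{nd+e}$.

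\begin{theorem}\label{first}
For large $n$ and $e\le(n-c_0)d$, the notions of $(n,e)$-stability and $(n,e)$-equivalence do not depend on $n$. For any $e\ge1$, an $(n,e)$-stable point $x$ represents a vertex of $\cB_{nd}$ if and only if
\begin{equation}\label{inbranch}
x\notin(B\cap M)+M_1.
\end{equation}
In particular, $\cB_{nd}[e]\cong\cB_{(n+1)d}[e]$ for $e\le(n-c_0)d$.
\end{theorem}
\begin{proof}
If $e\le(n-c_0)d$, then $p^n\kappa_n$ takes values in $M_e$. So in both definitions $\alpha*_nx$ can be replaced by $\alpha x$. A vertex of positive depth lies in $\cB_{nd}$ if and only if its ancestor of depth $1$ is not $S_{nd+1}$. This means that $x$ is not $(n,1)$-equivalent to $0$, which is (\ref{inbranch}).
\end{proof}

This proves Theorem \ref{main2}(1). To deal with the rest of the branch we need two estimates. Fix a linear complement $Z'$ to $Z$ in $V$.

\begin{lemma}\label{near}
There is a constant $C_0$ with the following property. If $n$ is large and $x=z+y$ is $(n,e)$-stable, with $z\in Z$ and $y\in Z'$, then
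$$\|y\|\le C_0\max(p^{-e/d},p^{-n}).$$
\end{lemma}
\begin{proof}
The function $y\mapsto\max_{u\in U}\|uy-y\|$ is a norm on $Z'$, and so it is equivalent to $\|\cdot\|$. By (\ref{kappa}), $uy-y=(u*_nx-x)-p^n\kappa_n(u,x)$.
\end{proof}

\begin{lemma}\label{depth}
There is an integer $c_1\ge0$ such that $\dep\cB_{nd}\le(n+c_1)d$ for all large $n$.
\end{lemma}
\begin{proof}
The set $\Sigma$ of points of $Z\cap M$ satisfying (\ref{inbranch}) is compact and disjoint from $B$. By Lemma \ref{bracket}, there is $c\ge0$ such that $\beta_z(T,T)\not\subseteq p^cT$ for all $z\in\Sigma$.

Let $x=z+y$ represent a vertex of depth $e\ge nd$ in $\cB_{nd}$. For large $n$, Lemma \ref{near} gives $y\in p^{c+1}M$. Hence $z\in\Sigma$, and there are $t,t'\in T$ with $x([t,t'])\notin p^cT$.

Put $m=nd+e$, and consider the Lie ring $N=\Lambda/I(p^nx,m)$. Under (\ref{rho}) it is identified with $T/T_m$, and $[t,t']$ corresponds to $-p^nx([t,t'])$. Since $m\ge2nd\ge(n+c)d$, we get $[N,N]\not\subseteq p^{n+c}N$. The submodules of $N$ form a chain, and so $p^{n+c}N\subseteq[N,N]$. As $N$ has class at most $2$,
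$$p^{2(n+c)}N\subseteq p^{n+c}[N,N]=[p^{n+c}N,N]\subseteq[[N,N],N]=0.$$
Thus $m\le2(n+c)d$, and we can take $c_1=2c$.
\end{proof}

\section{Slices}\label{slices}
In this section we attach to each point $z_0\in Z\cap M$ a local contraction which respects the orbits of the affine action of $A$ on $Z$. A bar denotes the image in $W$.

Let $H_0$ be the stabilizer of $\bar z_0$ in $H$, and let $\mathfrak q$ be a complement to its Lie algebra in $\mathfrak h$. The map $Y\mapsto Y\bar z_0$ is an isomorphism of $\mathfrak q$ onto the $H_0$-invariant subspace $\mathfrak h\bar z_0$ of $W$. By Corollary \ref{semisimple}, there is an $H_0$-invariant subspace $L$, with $B\subseteq L\subseteq Z$, such that
$$W=\mathfrak h\bar z_0\oplus L/B.$$
By the inverse function theorem, the map
$$(Y,s,y)\mapsto\exp(Y)(z_0+s)+y\qquad(Y\in\mathfrak q,\ s\in L,\ y\in Z')$$
is an analytic chart of $V$ around $z_0$, in which $Z$ is given by $y=0$. For $\lambda\in\{p,p^{-1}\}$ define $\Psi_\lambda$ near $z_0$ by
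$$\Psi_\lambda\bigl(\exp(Y)(z_0+s)+y\bigr)=\exp(\lambda Y)(z_0+\lambda s)+\lambda y.$$
The two maps are inverse to each other and fix $z_0$. They preserve $Z$, and
\begin{equation}\label{split}
\Psi_\lambda(z+y)=\Psi_\lambda(z)+\lambda y\qquad(z\in Z,\ y\in Z').
\end{equation}
The derivative of $\Psi_\lambda$ at $z_0$ is multiplication by $\lambda$. Therefore, as $x,x'\to z_0$,
\begin{equation}\label{strict}
\Psi_\lambda(x)-\Psi_\lambda(x')=\lambda(x-x')+o(\|x-x'\|).
\end{equation}
Because the norm is ultrametric, near $z_0$ the map $\Psi_\lambda$ multiplies all distances by exactly $|\lambda|$.

Fix a metric on the profinite group $A$ which is invariant under left and right translations.

\begin{lemma}\label{orbits}
For each $\eta>0$ there is a neighbourhood of $z_0$ in $Z$ with the following property. If $\alpha\in A$ and both $z$ and $\alpha z$ lie in this neighbourhood, then
$$\alpha'\Psi_\lambda(z)=\Psi_\lambda(\alpha z)$$
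for some $\alpha'\in A$ at distance less than $\eta$ from $\alpha$.
\end{lemma}
\begin{proof}
In this proof ``small'' means tending to $0$ as the neighbourhood shrinks, uniformly in $\alpha$ and $z$. Write
$$z=\exp(Y_1)(z_0+s_1),\qquad\alpha z=\exp(Y_2)(z_0+s_2),$$
with $Y_i\in\mathfrak q$ and $s_i\in L$ small. The element $\sigma=\exp(-Y_2)\,\alpha\exp(Y_1)$ of $A$ maps $z_0+s_1$ to $z_0+s_2$. Let $h$ be its linear part and put $w=\sigma z_0-z_0$. Then $s_2=w+hs_1$, and so $w$ is small.

We claim that $w\in B$. The vector $h\bar z_0-\bar z_0=\bar w$ is small, and the orbit map $H/H_0\to W$ is a continuous injection of a compact space. Hence $h=\exp(Y)h_0$ with $h_0\in H_0$ and $Y\in\mathfrak q$ small. In $W$ we obtain
$$\bar z_0+\bar s_2=\exp(Y)(\bar z_0+h_0\bar s_1),$$
where $h_0\bar s_1$ is a small element of $L/B$. The map $(Y,\bar s)\mapsto\exp(Y)(\bar z_0+\bar s)$ is injective near $0$ in $\mathfrak q\times L/B$. So $Y=0$, whence $h\in H_0$ and $\bar w=0$.

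Since $w$ is small, $(\lambda-1)w\in B\cap M$. Thus $\sigma'x=\sigma x+(\lambda-1)w$ defines an element $\sigma'$ of $A$ close to $\sigma$, with linear part $h$. It satisfies
$$\sigma'(z_0+\lambda s_1)=z_0+\lambda w+\lambda hs_1=z_0+\lambda s_2.$$
The element $\alpha'=\exp(\lambda Y_2)\,\sigma'\exp(-\lambda Y_1)$ has the required properties.
\end{proof}

\section{The whole branch}\label{final}
We keep the previous notation. Call a pair $(n,e)$ {\bf relevant} if $e\le(n+c_1)d$. By Lemma \ref{depth}, the other pairs do not contribute to $\cB_{nd}$. Note that $(n,e)$ is relevant if and only if $(n+1,e+d)$ is.

By Lemma \ref{near}, there is a constant $C\ge1$ such that, for every relevant pair with $n$ large and every $(n,e)$-stable point $z+y$ with $z\in Z$ and $y\in Z'$,
\begin{equation}\label{sizes}
p^{-n}\le C\eps,\qquad\|p^n\kappa_n\|\le C\eps,\qquad\|y\|\le C\eps,\qquad\text{where }\eps=p^{-e/d}.
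\end{equation}
So the non-linear term in (\ref{kappa}) is never much larger than the precision $\eps$ with which we work. It cannot be discarded, but it matters only through a bounded number of its digits.

\begin{lemma}\label{scaling}
Let $z_0\in Z\cap M$, and let $\Psi=\Psi_p$ be the map of Section \ref{slices}. There are integers $f\ge1$ and $n_1$ such that $\Psi$ maps $\Omega=z_0+M_f$ onto $z_0+M_{f+d}$, dividing distances by $p$, and such that the following hold for all $x,\tilde x\in\Omega$ and all relevant $(n,e)$ with $n\ge n_1$ and $e\ge f$.
\begin{enumerate}
\item The point $x$ is $(n,e)$-stable if and only if $\Psi(x)$ is $(n+1,e+d)$-stable.
\item If $x$ and $\tilde x$ are $(n,e)$-stable, then they are $(n,e)$-equivalent if and only if $\Psi(x)$ and $\Psi(\tilde x)$ are $(n+1,e+d)$-equivalent.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $f$, the statement about $\Psi(\Omega)$ follows from (\ref{strict}), applied to $\Psi_p$ and to its inverse.

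Put $(n',e')=(n+1,e+d)$ if $\lambda=p$, and $(n',e')=(n-1,e-d)$ if $\lambda=p^{-1}$. With $\eps=p^{-e/d}$ we have $p^{n'}=\lambda p^n$ and $p^{-e'/d}=|\lambda|\eps$. We show that, for both values of $\lambda$ and all large $f$ and $n$, the map $\Psi_\lambda$ carries $(n,e)$-stability and $(n,e)$-equivalence on $z_0+M_f$ to $(n',e')$-stability and $(n',e')$-equivalence. The case $\lambda=p^{-1}$, with $f+d$ in place of $f$, then gives the converse implications in the lemma.

Below, $o(\eps)$ stands for a vector whose norm divided by $\eps$ tends to $0$ as $f,n\to\infty$, uniformly in all the other data. Let $x=z+y\in z_0+M_f$ be $(n,e)$-stable, and put $x'=\Psi_\lambda(x)$. By (\ref{sizes}) and $e\ge f$, the points $x$, $x'$ and $z$ tend to $z_0$ as $f\to\infty$. By (\ref{split}), $x'=\Psi_\lambda(z)+\lambda y$. The functions $\kappa_n$ converge uniformly to a uniformly continuous function, and $p^{-n}\le C\eps$. Therefore
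\begin{equation}\label{close}
p^n\kappa_{n'}(\alpha',x')=p^n\kappa_n(\alpha,x)+o(\eps),
\end{equation}
provided that the distance between $\alpha'$ and $\alpha$ tends to $0$ as $f\to\infty$.

{\it Step 1.} The point $x'$ is $(n',e')$-stable.

Every $u\in U$ fixes $z$ and $\Psi_\lambda(z)$, as they lie in $Z$. So (\ref{kappa}) and (\ref{close}) give
$$u*_{n'}x'-x'=\lambda\bigl(uy-y+p^n\kappa_{n'}(u,x')\bigr)=\lambda(u*_nx-x)+o(\eps).$$
For large $f$ and $n$, the right side has norm at most $|\lambda|\eps$.

{\it Step 2.} If $\tilde x\in z_0+M_f$ is $(n,e)$-equivalent to $x$, then $\Psi_\lambda(\tilde x)$ is $(n',e')$-equivalent to $x'$.

Let $\|\alpha*_nx-\tilde x\|\le\eps$, and let $h$ be the linear part of $\alpha$. By (\ref{kappa}) and (\ref{sizes}),
$$\alpha*_nx=\alpha z+\xi,\qquad\xi=hy+p^n\kappa_n(\alpha,x),\qquad\|\xi\|\le C\eps.$$
So $\alpha z$ also tends to $z_0$ as $f\to\infty$. Lemma \ref{orbits} provides $\alpha'\in A$ with $\alpha'\Psi_\lambda(z)=\Psi_\lambda(\alpha z)$, whose distance from $\alpha$ tends to $0$. If $h'$ is its linear part, then $h'y=hy+o(\eps)$. Using (\ref{close}) and then (\ref{strict}), we find
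\begin{align*}
\alpha'*_{n'}x'&=\alpha'\Psi_\lambda(z)+\lambda\bigl(h'y+p^n\kappa_{n'}(\alpha',x')\bigr)\\
&=\Psi_\lambda(\alpha z)+\lambda\xi+o(\eps)\\
&=\Psi_\lambda(\alpha*_nx)+o(\eps).
\end{align*}
Finally, $\|\Psi_\lambda(\alpha*_nx)-\Psi_\lambda(\tilde x)\|\le|\lambda|\eps$. Hence $\|\alpha'*_{n'}x'-\Psi_\lambda(\tilde x)\|\le|\lambda|\eps$ for large $f$ and $n$.
\end{proof}

\begin{corollary}\label{trees}
In the notation of Lemma \ref{scaling}, let $n\ge n_1$, $e\ge f$ and $x\in\Omega$. Then $x$ represents a vertex $G\in\cB_{nd}(e)$ if and only if $\Psi(x)$ represents a vertex $G'\in\cB_{(n+1)d}(e+d)$. In this case $\cD(G)\cong\cD(G')$.
\end{corollary}
\begin{proof}
Either condition implies that $(n,e)$ is relevant. Since $\Psi(x)\equiv x\pmod{M_1}$, the first statement follows from Lemma \ref{scaling}(1) and (\ref{inbranch}).

Let $e'\ge e$. The descendants of $G$ in $\cB_{nd}(e')$ are the classes of the $(n,e')$-stable points in $x+M_e$, because any representative of a descendant can be moved into this ball by $\Gamma_{nd}$. In the same way, the descendants of $G'$ in $\cB_{(n+1)d}(e'+d)$ are the classes of the $(n+1,e'+d)$-stable points in $\Psi(x)+M_{e+d}=\Psi(x+M_e)$. If $(n,e')$ is relevant, then $\Psi$ induces a bijection between these two sets of classes by Lemma \ref{scaling}. If it is not relevant, both sets are empty. The bijections are all induced by the same map of points, so they commute with passing to the parent.
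\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
By compactness, there are finitely many points of $Z\cap M$, with maps $\Psi^{(i)}$ and balls $\Omega^{(i)}$ as in Lemma \ref{scaling}, such that the smaller balls $\Psi^{(i)}(\Omega^{(i)})\subseteq\Omega^{(i)}$ cover $Z\cap M$. Choose $e_0$ larger than all the corresponding integers $f$, and so large that $Cp^{-e_0/d}$ is less than the radius of each of the smaller balls. By (\ref{sizes}), for large $n$ and $e\ge e_0$, every point which represents a vertex of $\cB_{nd}(e)$ lies in one of the smaller balls.

By Theorem \ref{first}, for all large $n$ the trees $\cB_{nd}[e_0+d]$ consist of the same classes of points of $M$. Let $\cA$ be this common tree of classes, and let $\iota_{nd}$ send a class to the group it represents.

For each $v\in\cA(e_0+d)$, choose a point representing $v$ and write it as $\Psi^{(i)}(x)$ with $x\in\Omega^{(i)}$. These choices do not involve $n$. By Corollary \ref{trees}, the point $x$ represents a vertex $\nu(v)\in\cA(e_0)$, and
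$$\cD\bigl(\iota_{(n+1)d}(v)\bigr)\cong\cD\bigl(\iota_{nd}(\nu(v))\bigr)$$
for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
It is enough to treat each residue class separately and then to take the largest constants. Part 1 was proved in Section \ref{upper}.

Let $e_0$ be as in the previous proof, and let $e\ge e_0$. Every vertex of $\cB_{nd}(e)$ is represented by a point of some $\Omega^{(i)}$, and every vertex of $\cB_{(n+1)d}(e+d)$ by a point of some $\Psi^{(i)}(\Omega^{(i)})$. So part 2 follows from Corollary \ref{trees}.

By part 1, whether $\cB_j(e_0)$ is empty depends, for large $j$, only on the class of $j$ modulo $d$. If it is empty, then $\cB_{j+d}\cong\cB_j$ by part 1. If it is not, then part 2 with $e=e_0$ gives $\dep\cB_{j+d}=\dep\cB_j+d$. In that case $\dep\cB_j-j$ is eventually constant on the residue class, and part 3 follows after enlarging $k_0$.
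\end{proof}

\begin{proof}[Proof of Corollary \ref{rat}]
Fix a residue class and a large $j_1$ in it, and use the notation of Theorem \ref{main}. For $v\in\cA(e)$ and $n\ge0$, let $P_{v,n}(t_2)$ be the polynomial which counts the vertices of $\cD(\iota_{j_1+nd}(v))$ by depth. Let $a_v(t_2)$ count in the same way the descendants of $v$ in $\cA$ at distance less than $d$, including $v$ itself. Let $E_{vv'}$ be the number of descendants $v''\in\cA(e+d)$ of $v$ with $\nu(v'')=v'$.

By Theorem \ref{main}, the column vectors $P_n=(P_{v,n})$ and $a=(a_v)$ and the matrix $E=(E_{vv'})$ satisfy
$$P_{n+1}=a+t_2^d\,EP_n.$$
Therefore
$$\sum_{n\ge0}P_n\,t_1^{nd}=\bigl(1-t_1^dt_2^dE\bigr)^{-1}\Bigl(P_0+\frac{t_1^d}{1-t_1^d}\,a\Bigr).$$
The polynomial which counts the vertices of $\cB_{j_1+nd}$ by depth is
$$\sum_{i<e}|\cA(i)|\,t_2^i+t_2^e\sum_{v\in\cA(e)}P_{v,n}(t_2).$$
Summing over $n$ and over the $d$ residue classes, we obtain a rational function.
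\end{proof}

\end{document}
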